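\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{A negatively curved Higman embedding theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We embed every recursively presented group $A$ malnormally in a finitely presented group, each of whose subgroups is virtually cyclic, acylindrically hyperbolic or conjugate into $A$. In particular, Higman's embedding theorem holds within the class of groups with no Baumslag--Solitar subgroups. The same construction gives a finitely presented group with unsolvable word problem that acts uniformly properly on a hyperbolic graph of bounded valence.
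\end{abstract}

\section{Introduction}

A group is {\em recursively presented} if it has a presentation on generators $g_1,g_2,\dots$ whose relators can be listed by an algorithm.
Higman \cite{higman} proved that every such group embeds in a finitely presented group.
The larger group has to carry out a computation, and the usual ways of arranging this rely on commuting elements.
They produce copies of $\Z^2$ whichever group one starts with.
We will show that the computation can be done in negative curvature.

Two weak forms of hyperbolicity will be relevant.
A group is {\em acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a hyperbolic space \cite{osin}.
An action is {\em uniformly proper} if the number of elements moving a point $x$ by at most $r$ has a bound depending on $r$ alone.
Coulon and Osin \cite{coulonosin} point out that if a group acts uniformly properly on a hyperbolic space, then each of its subgroups is virtually cyclic or acylindrically hyperbolic.
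We use a relative form of this dichotomy.

\begin{definition}
	A subgroup $A$ of a group $K$ is {\em tame} if the following hold:
	\begin{enumerate}
		\item $A$ is malnormal, that is, $A\cap gAg^{-1}=1$ for all $g\in K\smallsetminus A$.
		\item Every element of finite order in $K$ is conjugate into $A$.
		\item Every subgroup of $K$ is virtually cyclic, acylindrically hyperbolic or conjugate into $A$.
	\end{enumerate}
\end{definition}

Our main result is the following.

\begin{theorem}\label{mainthm}
	Every recursively presented group embeds as a tame subgroup of a finitely presented group.
\end{theorem}

Thus, virtually cyclic groups aside, passing to a finite presentation need not create any new amenable subgroups, simple subgroups, torsion subgroups or direct products of infinite groups.

\begin{corollary}\label{maincor}
	A recursively presented group with one of the following properties embeds in a finitely presented group with the same property:
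	\begin{enumerate}
		\item It does not contain $\Z^2$.
		\item It contains no Baumslag--Solitar group.
		\item It is torsion-free and its non-trivial elements have cyclic centralisers.
		\item Each of its subgroups is virtually solvable or contains a non-abelian free group.
		\item Each of its subgroups is virtually cyclic or acylindrically hyperbolic.
	\end{enumerate}
	Moreover, there is a finitely presented group with the last property that contains every hyperbolic group.
\end{corollary}

Finitely presented groups which are not hyperbolic and have no Baumslag--Solitar subgroups were found by Brady \cite{brady}, and examples of type $F$ by Italiano, Martelli and Migliorini \cite{imm}.
Those examples lie in hyperbolic groups.
Corollary \ref{maincor} says exactly which finitely generated groups occur in a finitely presented group with no Baumslag--Solitar subgroups: the two obvious restrictions are the only ones.

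Our starting point was the problem of how far a group acting uniformly properly on a hyperbolic space can be from a subgroup of a hyperbolic group.
Coulon and Osin \cite{coulonosin} found such a group that is not residually finite.
Kropholler \cite{kropholler} found uncountably many of type $FP_2$, and Kropholler and Vankov \cite{kv} found uncountably many that are not virtually torsion-free.
Hyperbolic groups themselves have since been shown to fail residual finiteness \cite{openairf}, and hence virtual torsion-freeness \cite{kw}, while counting arguments say nothing about finitely presented groups.
We show that even solvability of the word problem can fail.

\begin{theorem}\label{wpthm}
	There is a finitely presented group with unsolvable word problem that acts freely, and hence uniformly properly, on a hyperbolic graph of bounded valence.
\end{theorem}

Both theorems come from one finitely generated subgroup $H$ of a hyperbolic group.
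As in \cite{kv}, the relators of $H$ are spread over an infinite complex.
Here the complex is built on the space-time diagram of a Turing machine, and a relator of $H$ appears wherever the machine prints a relator of the given group $A$.
We embed $H$ in two groups.
The first is a small cancellation group $L$ over $A$, in which the relators of $H$ imply those of $A$.
The second is a finitely presented subgroup $N$ of a hyperbolic group, in which the relators of $H$ follow from finitely many relations.
This makes $L*_HN$ finitely presented.
The group $N$ is the kernel of a map to $\Z^2$ that records position in the space-time diagram, and this forces $H$ to be malnormal in $N$.
Theorem \ref{mainthm} follows, and the group in Theorem \ref{wpthm} is $N*_HN$.

There are many refinements of Higman's theorem.
The embedding can preserve solvability of the word problem \cite{clapham}, its complexity \cite{bors}, or asphericity \cite{sapir}, and the larger group can be of type $F_\infty$ \cite{openaif}.
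See \cite{ffz} for a recent discussion.
The closest result that we know of is due to Wagner \cite{wagner}, who obtains malnormal embeddings using $S$-machines.
The new feature of Theorem \ref{mainthm} is the control over all subgroups.
Our proof does not use any earlier form of Higman's theorem, but the idea of letting a finitely generated subgroup carry infinitely many relations is taken from his rope trick.

The presentation we use for the machine descends from the Rips construction \cite{rips, wise}.
It is closest to the variant of Dani and Riley \cite{daniriley}, who suggested emulating machines in hyperbolic groups.
Kazachkov \cite{kazachkov} has encoded computations in free subgroups of right-angled Artin groups.
The group $N$ is a relative version of the examples of Brady \cite{brady} and of Kropholler and Llosa Isenrich \cite{kli}, and we perturb characters as in \cite{limp}.

We do not claim that the groups given by Theorem \ref{mainthm} act uniformly properly on a hyperbolic space when $A$ does.
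We leave this open.

\begin{question}
	Does every finitely generated, recursively presented group that acts uniformly properly on a hyperbolic space embed in a finitely presented group with such an action?
\end{question}

Section 2 gives two ways of producing tame subgroups.
In Section 3, we enlarge $A$ so that its relators become embedded loops.
Section 4 contains the construction of the subgroup that carries the computation.
We embed it in $L$ in Section 5, and construct $N$ in Section 6.
The theorems are proved in Section 7.

\section{Small cancellation and tame subgroups}

Let $P$ be a group, possibly trivial, and let $S$ be a finite set.
We write elements of $F(S)*P$ as words in the alphabet $S^{\pm1}\sqcup(P\smallsetminus\{1\})$, and $|w|$ is the number of letters of $w$.
A word is {\em reduced} if no two consecutive letters are mutually inverse or both in $P$.

Let $R$ be a finite set of cyclically reduced words and put $G_R=(F(S)*P)/\ncl{R}$.
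By a {\em relator} we mean a cyclic permutation of an element of $R$ or of its inverse.
We call $R$ {\em sparse} if each $r\in R$ satisfies the following:
\begin{enumerate}
	\item $|r|\geq100$, and no two cyclically consecutive letters of $r$ are equal.
	\item A subword of the cyclic word $r$ of length at least $|r|/20$ occurs in only one place among the cyclic words of $R$ and their inverses.
\end{enumerate}
A sparse set satisfies $C'(1/12)$ over the free product of $P$ and the cyclic groups $\langle s\rangle$, $s\in S$.
So Greendlinger's lemma \cite[Theorem V.9.3]{ls} takes the following form.

\begin{lemma}\label{lem:green}
	If $R$ is sparse, then every non-empty reduced word that is trivial in $G_R$ contains more than three quarters of a relator.
	In particular, $P$ embeds in $G_R$ and the elements of $S$ are non-trivial.
\end{lemma}

A {\em labelled graph} is a connected graph whose oriented edges are labelled by letters, with opposite orientations having inverse labels.
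We require that it be {\em folded}, meaning that the edges leaving a vertex have distinct labels.
We also require that the edges with labels in $P$ form disjoint copies of the Cayley graph of $P$ with respect to $P\smallsetminus\{1\}$.

A labelled graph $\Xi$ is {\em closed} if every path labelled by more than half of a relator extends to a loop labelled by that relator.
Since $\Xi$ is folded, it is enough to find such a loop agreeing with the path on one corresponding edge.
Let $\Xi^+$ be the complex obtained by attaching a disk to each loop labelled by an element of $R$, and collapsing each copy of the Cayley graph of $P$ to a point.
The next lemma is a standard injectivity criterion, compare \cite{mw}.

\begin{lemma}\label{lem:closed}
	Let $R$ be sparse and $\Xi$ be closed.
	A path in $\Xi$ whose label is trivial in $G_R$ is a loop, and is null-homotopic in $\Xi^+$.
\end{lemma}
\begin{proof}
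	We induct on the length of the path.
	If the label is not reduced, remove a backtrack or combine two edges labelled in $P$.
	If it is reduced and non-empty, then it contains more than half of a relator.
	Replace this subpath by the other part of the corresponding loop.
	Each move shortens the path and preserves its endpoints, the element of $G_R$ it represents and its homotopy class in $\Xi^+$.
\end{proof}

Note that a tame subgroup of a tame subgroup is tame.
We will build tame embeddings in steps of two kinds.

\begin{lemma}\label{lem:sctame}
	If $R$ is sparse, then $P$ is tame in $G_R$.
\end{lemma}
\begin{proof}
	Suppose that $gug^{-1}u'=1$, with $u,u'\in P\smallsetminus\{1\}$ and $g\notin P$.
	We may take $g$ to be a shortest word representing an element of $PgP$.
	Then $gug^{-1}u'$ is reduced, so it contains more than three quarters of a relator $r$.
	At most $|r|/2$ of these letters lie in each of $g$ and $g^{-1}$, so at least $|r|/4-2$ lie in each.
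	Hence a suffix of $g$ of this length occurs in both $r$ and $r^{-1}$, which contradicts sparseness.

	Suppose that an element of finite order $n$ is not conjugate into $P$, and let $w$ be a shortest word representing one of its conjugates.
	Then $w^n$ is reduced, so it contains a subword $s$ of a relator $r$ with $|s|>3|r|/4$.
	No cyclic permutation of $w$ contains more than half of $r$, so $|w|\leq|r|/2$.
	The prefix of $s$ of length $|s|-|w|>|r|/4$ is then also a suffix of $s$, which again contradicts sparseness.

	Finally, Lemma \ref{lem:green} gives a linear relative isoperimetric inequality, so $G_R$ is hyperbolic relative to $P$ \cite{osinrel}.
	Its action on the relative Cayley graph is acylindrical \cite{osin}, and a subgroup with bounded orbits is finite or conjugate into $P$.
\end{proof}

\begin{lemma}\label{lem:amalgam}
	Let $K=L*_HN$, where $N$ is a subgroup of a torsion-free hyperbolic group and $H$ is malnormal in $N$.
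	Let $A$ be a tame subgroup of $L$ whose conjugates in $L$ all meet $H$ trivially.
	Then $A$ is tame in $K$.
\end{lemma}
\begin{proof}
	A path of length 3 in the Bass--Serre tree has an interior vertex whose stabiliser is conjugate to $N$.
	By malnormality, the pointwise stabiliser of the path is trivial.
	So the action is acylindrical, and a subgroup with no fixed vertex is virtually cyclic or acylindrically hyperbolic.
	The same dichotomy holds for subgroups of $N$, and subgroups of $L$ are covered by the hypothesis.
	An element of finite order fixes a vertex, so it is conjugate into $L$ and thus into $A$.

	A non-trivial element of $A$ fixes the vertex stabilised by $L$ and no edge at that vertex, so it fixes no other vertex.
	Therefore $A\cap gAg^{-1}\neq1$ implies $g\in L$, and then $g\in A$.
\end{proof}

As a first application, we reduce Theorem \ref{mainthm} to the finitely generated case.

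\begin{lemma}\label{lem:fg}
	Every recursively presented group $A$ is a tame subgroup of a finitely generated recursively presented group.
\end{lemma}
\begin{proof}
	The free group $F_2=F(a,b)$ has a malnormal subgroup of rank 3, see for instance \cite{daniriley}.
	Let $u,a',b'$ be a basis of it, let $\theta$ be the endomorphism $a\mapsto a'$, $b\mapsto b'$, and put $u_i=\theta^{i-1}(u)$.
	Each of the groups $\langle u_1\rangle*\dots*\langle u_i\rangle*\theta^i(F_2)$ is malnormal in the previous one.
	So each $\langle u_1,\dots,u_i\rangle$ is malnormal in $F_2$, and hence so is their union, which has basis $u_1,u_2,\dots$.

	Let $g_1,g_2,\dots$ be the generators of $A$.
	The elements $g_iu_i$ freely generate a subgroup of $A*F_2$ that meets the kernel of $A*F_2\to F_2$ trivially.
	Amalgamate $A*F_2$ with a second copy of $F_2$ by identifying $g_iu_i$ with the second copy of $u_i$.
	The result is recursively presented and is generated by the two copies of $F_2$.
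	It contains $A$ as a tame subgroup by Lemma \ref{lem:sctame}, with $R$ empty, and Lemma \ref{lem:amalgam}.
\end{proof}

\section{Replacing relators by embedded loops}

From now on, $F$ is the free group on $g_1,\dots,g_\nu$ and $A=F/\ncl{r_1,r_2,\dots}$.
After adding a redundant generator and repeating relators if necessary, we can assume that $(r_n)$ is an infinite computable sequence of non-trivial elements of $F$.

In Section 5 we will need the relators to be embedded loops in a Cayley graph.
We cannot test for this in $A$, whose word problem may be unsolvable.
So we add generators that allow a loop to be pushed off itself.

Let $\lambda$ be a large multiple of 100.
For $\alpha,\beta\in\{0,1\}$ and $1\leq i\leq\nu+2$, choose words $V_{\alpha i\beta}=a^{\pm1}b^{\pm1}\cdots a^{\pm1}b^{\pm1}$ of length $\lambda$, such that no word of length $\lambda/100$ occurs in two places among them and their inverses.
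Random signs will do, since there are $O(\lambda^2)$ pairs of places and each pair agrees with exponentially small probability.
Put $s_i=g_ia$ for $i\leq\nu$, and $s_{\nu+1}=a$, $s_{\nu+2}=b$.
For any quotient $D$ of $F$, define
$$P(D)=\big(F(a,b,t_0,t_1)*D\big)\big/\ncl{t_\alpha^{-1}s_it_\beta V_{\alpha i\beta}^{-1}}.$$
Here we omit the letter $g_i$ if it is trivial in $D$.
The set of relators is sparse, so $D$ is tame in $P(D)$.
Let $Q=P(1)$ and $Q_0=\langle a,b\rangle\leq Q$.

Let $\Lambda$ be the graph with two vertices $0,1$ and, for each $\alpha,i,\beta$, an arc from $\alpha$ to $\beta$ labelled $V_{\alpha i\beta}$.
Fold together common initial segments of the arcs leaving each vertex, and call the result $\bar\Lambda$.
These segments have length less than $\lambda/100$.
So $\bar\Lambda$ is a folded graph made of two trees of radius $\lambda/100$, whose leaves are joined in pairs by the disjoint middle parts of the arcs.
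Sending $\alpha$ to $Q_0t_\alpha$ defines a label-preserving map from $\bar\Lambda$ to the Schreier graph of $Q_0\backslash Q$.

\begin{lemma}\label{lem:cosets}
	This map is injective.
\end{lemma}
\begin{proof}
	Add to $\bar\Lambda$ vertices $o_0,o_1,\dots$, each with loops labelled $a$ and $b$.
	For $\alpha=0,1$, add edges labelled $t_\alpha$ from $o_0$ to $\alpha$ and from each $o_{j+1}$ to $o_j$.
	We check that the resulting labelled graph is closed for the presentation of $Q$.

	A path labelled by more than half of a relator contains $\lambda/5$ consecutive letters of the corresponding $V_{\alpha i\beta}^{\pm1}$.
	If these are read at $o_j$, then the relator closes up through $o_{j+1}$.
	Otherwise they are read in $\bar\Lambda$, and include $\lambda/100$ consecutive edges of one arc.
	This must be the arc labelled $V_{\alpha i\beta}$, read at the correct place, and the relator closes up through $o_0$.

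	Now let $u,u'$ label paths from $o_0$ to two vertices of $\bar\Lambda$, and suppose that $Q_0u=Q_0u'$.
	Then $u^{-1}wu'$ is trivial in $Q$ for some word $w$ in $a,b$.
	It labels a path between the two vertices, so they are equal by Lemma \ref{lem:closed}.
\end{proof}

Call a word in $a^{\pm1},b^{\pm1}$ {\em self-avoiding} if its prefixes represent distinct elements of $Q$.

\begin{proposition}\label{prop:simple}
	There is an algorithm that, given $n$, finds self-avoiding words $w_n,w_n'$ of the same positive length such that $r_n$ is conjugate to $w_nw_n'^{-1}$ in $P(F)$.
\end{proposition}
\begin{proof}
	Let $C$ be the Cayley graph of $Q_0$ with one edge from $g$ to $gs_i$ for each $i$.
	Let $C_2$ be the graph with vertex set $Q_0\times\{0,1\}$ and an edge from $(g,\alpha)$ to $(gs_i,\beta)$ for each $\alpha,i,\beta$.
	This is a cover of $\Lambda$ with deck group $Q_0$.
	Let $\bar C_2$ be the corresponding cover of $\bar\Lambda$, which has a tree for each vertex of $C_2$ and an arc for each edge.
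	The assignment $(g,\alpha)\mapsto gt_\alpha$ gives a $Q_0$-equivariant map from $\bar C_2$ to the Cayley graph of $Q$.
	It is injective by Lemma \ref{lem:cosets}.

	Consider a non-empty cyclically reduced word in the symbols $s_i$ that labels a loop in $C$.
	Suppose that the cyclic sequence of vertices of this loop is divided into $2m$ intervals, possibly empty, none of which repeats a vertex.
	Lift the loop to $C_2$, using second coordinate $0$ on the odd intervals and $1$ on the even ones.
	Merging the intervals in pairs gives $m$ intervals with no repeated vertex.
	As the loop does not backtrack, the edges following the vertices of one such interval are also distinct.

	Now pass to $\bar C_2$ and tighten the loop inside each tree.
	Each vertex of the loop, with the edge following it, is replaced by an embedded path in its tree followed by an arc.
	So the vertices of the new loop are divided into $m$ intervals with no repeated vertex, and this remains true in the Cayley graph of $Q$.
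	The label of the new loop is a non-empty cyclically reduced word in $a,b$ of even length.
	It is the cyclic reduction of a product of words $V_{\alpha i\beta}^{\pm1}$, so it can be computed, and the defining relations show that it is conjugate in $P(F)$ to the original word.
	Since $a$ and $b$ are among the $s_i$, we can repeat the process.

	Start by writing $r_n$ in terms of the $s_i$ and cyclically reducing.
	This word labels a loop in $C$, because $F$ has trivial image in $Q$.
	Divide its vertices into $2^k$ intervals of size at most one, where $k\geq1$.
	After $k$ steps we have an embedded loop of even length, and we cut it in half to obtain $w_n$ and $w_n'$.
\end{proof}

\section{A computation inside a hyperbolic group}

Let $\omega_n$ be the word over the alphabet of {\em pairs} $\{a^{\pm1},b^{\pm1}\}^2$ whose two coordinates are $w_n$ and $w_n'$.
We also fix a recursively enumerable, non-recursive set $W$ of positive integers, which is needed only for Theorem \ref{wpthm}.

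Take a deterministic Turing machine whose tape has cells $1,2,\dots$ and three tracks, and which runs forever from a blank tape as follows.
The first track is for working.
The second, the {\em output}, always holds a finite prefix of $[\omega_1][\omega_2][\omega_3]\cdots$ followed by blanks, and the length of this prefix tends to infinity.
On the third, cell $i$ eventually receives a permanent {\em mark} if and only if $i\in W$.

Colour $(i,j)\in\N^2$ by the contents of cell $i$ at time $j$, including the state of the machine if the head is there.
The head starts in cell 1.
We use two extra colours: $\#$ for all the points $(0,j)$, and $\flat$ for the blank points $(i,0)$ with $i\geq2$.
Then the colour of $(i+1,j+1)$ is a function of the colours of $(i,j)$, $(i+1,j)$ and $(i+2,j)$.

Let $\mathcal A$ consist of the finitely many colours that occur, together with letters $x_1,y_1,x_2,y_2,z,v,h,e$.
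Let $\eps_1,\eps_2$ be the standard basis of $\Z^2$.
Define $\psi\colon\mathcal A\to\Z^2$ by $\psi(x_k)=\psi(y_k)=\eps_k$, with $\psi=0$ on the other letters.
Let $\Delta$ be the following graph with vertex set $\N^2$, in which an edge labelled $\sigma$ goes from $u$ to $u+\psi(\sigma)$.
Every vertex $u=(i,j)$ is the origin of edges labelled $x_1,y_1,x_2,y_2,z,v$ and of a loop labelled by its colour.
It has an $h$-loop if $i\in W$.
It has an $e$-loop if the output symbol at $u-\eps_1$ is a left bracket or a pair.

We describe $\Delta$ by {\em rules}, each consisting of a subgraph $\Pi$ of $\Delta$, the premise, and a conclusion $\pi$ in $\Delta$.
\begin{enumerate}
	\item[(R1)] $\Pi$ is a vertex and $\pi$ is the loop $x_ky_k^{-1}$ based there. We take two copies of each of these rules.
	\item[(R2)] $\Pi$ is a vertex and $\pi$ is the loop $x_kzx_k^{-1}$ or $x_kvx_k^{-1}$ based there.
	\item[(R3)] $\Pi$ is a path $x_2^{-1}x_1x_2$ and $\pi$ is the $x_1$-edge joining its endpoints.
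	\item[(R4)] $\Pi$ consists of the colour loops at $u$, $u+\eps_1$, $u+2\eps_1$ and $\pi$ is the colour loop at $u+\eps_1+\eps_2$. Or $\Pi$ is a $\#$-loop at $u$ and $\pi$ is the $\#$-loop at $u+\eps_2$. Or $\Pi$ is a $\flat$-loop at $u$ and $\pi$ is the $\flat$-loop at $u+\eps_1$.
	\item[(R5)] $\Pi$ is a marked colour loop at $u$, or an $h$-loop at $u+\eps_2$, and $\pi$ is the $h$-loop at $u$.
	\item[(R6)] $\Pi$ is a colour loop at $u$ with non-blank output symbol. For a left bracket, $\pi$ is the $e$-loop at $u+\eps_1$. For a right bracket, it is the $e$-loop at $u$. For a pair, it consists of both.
\end{enumerate}
In (R4)--(R6), we add to $\Pi$ the $x_1$- and $x_2$-edges between the vertices involved, so that $\Pi$ is connected and contains the vertices of $\pi$.
In each case, if a translate of $\Pi$ lies in $\Delta$, then so does the same translate of $\pi$.
There are finitely many rules up to translation, and we keep one from each class.

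Let $\ell\geq1000$ be a large multiple of 20.
For each rule, choose a cyclically reduced loop of length $\ell$ in $\Delta$, called its {\em template}, with these properties:
\begin{enumerate}
	\item[(T1)] It has the form $\pi U$, except for a pair in (R6), where it starts at $u$ and has the form $eUe^{-1}U'$, with $U$ ending at $u+\eps_1$ and $|U|=|U'|$. The paths $U,U'$ use only edges of $\Pi$ and the $z$- and $v$-loops at its vertices.
	\item[(T2)] Every subpath of the cycle of length $\ell/20$ passes over all of $\Pi$.
	\item[(T3)] Exactly two of its letters are $v$, and they are antipodal.
\end{enumerate}
To find one, let $U$ and $U'$ repeat a fixed tour of $\Pi$ and then follow a fixed path to the required endpoint, with $z^3$ inserted before and after each edge.
Adjust the length with a bounded number of further letters $z$.
If $\Pi$ is a vertex, just take a power of $z$.
More than two thirds of the positions now hold a letter $z$ of $U$ or $U'$, so two of these are antipodal, and we change them to $v$.
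When $\pi=x_kvx_k^{-1}$, we change only the letter opposite the existing $v$.

Next we take a branched cover, which makes the templates satisfy small cancellation.
Assign distinct powers $k_o$ of 11 to all the positions $o$ in all the templates, and choose a prime $p>10\max k_o$.
Let $S=\{\sigma(i)\mid\sigma\in\mathcal A,\ i\in\Z/p\Z\}$.
For each template and each $i\in\Z/p\Z$, form a word by replacing the letter $\sigma^{\pm1}$ in position $o$ with $\sigma(i+k_o)^{\pm1}$.
Let $R$ be the set of these words, and put
$$G=\langle S\mid R\rangle.$$
Since the templates are loops, $\sigma(i)\mapsto\psi(\sigma)$ defines a homomorphism $\psi\colon G\to\Z^2$.
Let $\Delta_p$ be obtained from $\Delta$ by replacing each edge labelled $\sigma$ with $p$ parallel edges labelled $\sigma(i)$, which we still call $\sigma$-edges.

Recall that a square complex is {\em VH} if its edges are divided into vertical and horizontal ones, alternating around each square.

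\begin{proposition}\label{prop:G}
	\leavevmode
	\begin{enumerate}
		\item No word of length 2 occurs in two places among the cyclic words of $R$ and their inverses. So $R$ is sparse, and $G$ is torsion-free and hyperbolic.
		\item $G$ is the fundamental group of a finite VH square complex whose vertex links are connected and have girth at least 6.
		\item A path in $\Delta_p$ labelled by $\ell/20$ consecutive letters of a relator extends to a loop labelled by that relator.
	\end{enumerate}
\end{proposition}
\begin{proof}
	Let $\Omega$ be the Whitehead graph of the templates.
	It has a vertex for each end of each letter of $\mathcal A$, and an edge for each {\em corner}, that is, each pair $(o,o')$ of consecutive positions.
	No edge is a loop, as the templates are cyclically reduced.
	The Whitehead graph $\Omega_p$ of $R$ is the $\Z/p\Z$-cover of $\Omega$ given by the cocycle $(o,o')\mapsto k_{o'}-k_o$.

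	Consider a closed non-backtracking path of length at most 5 in $\Omega$.
	It defines a non-zero 1-chain, since otherwise it would use at most two edges and so wind around a bigon.
	The value of the cocycle on it is $\sum c_ok_o$ with $|c_o|\leq5$, where $(c_o)$ is the boundary of this chain when corners are regarded as edges joining positions.
	The chain cannot include all the corners of a template, so some $c_o$ is non-zero.
	By the choice of $k_o$ and $p$, the value is non-zero modulo $p$.
	Hence $\Omega_p$ has girth at least 6, which gives (1).

	The two ends of $z$ are joined by several edges of $\Omega$, and every other vertex is within distance 2 of them.
	So $\Omega$ is connected and the cocycle is non-zero on a bigon.
	Thus $\Omega_p$ is connected.
	By (T3), each 2-cell of the presentation complex is a $1\times(\ell/2-1)$ rectangle whose short sides are its $v$-edges.
	Divide it into squares by new edges, and declare these and the $v$-edges vertical.
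	The link of the only vertex is a subdivision of $\Omega_p$, which gives (2).

	A path as in (3) projects to a translate of a subpath of a template.
	By (T2), the corresponding translate of the premise lies in $\Delta$.
	Hence so does the translate of the whole template, and this lifts to the required loop.
\end{proof}

In particular, $\Delta_p$ is closed.
Let $Y=\Delta_p^+$, based at $(0,0)$.
By Lemma \ref{lem:closed}, the group $H_0=\pi_1(Y)$ is a subgroup of $G$, and it lies in $\ker\psi$.
Let $\widehat Y$ be obtained from $Y$ by deleting the $e$-edges and the 2-cells containing them, and let $\widehat H_0=\pi_1(\widehat Y)$.

The deleted cells come from (R6).
An $e$-edge at $u$ lies on exactly one cell coming from the colour at $u-\eps_1$.
It also lies on exactly one coming from the colour at $u$, unless the output there is blank.
So the deleted cells form finite chains, which we call {\em bands}.
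A band has $e$-edges $e_0,\dots,e_m$ and cells with boundaries
$$e_0U_0,\qquad e_{j-1}U_je_j^{-1}U_j'\quad(1\leq j\leq m),\qquad e_mU_{m+1}.$$
The last cell may be absent, and we call the band {\em complete} if it is present.
The pairs belonging to the $m$ middle cells spell a prefix of some $\omega_n$, and all of $\omega_n$ if the band is complete.
Every $\omega_n$ is spelled by a complete band.
To each complete band we associate the loop
$$\gamma=U_m'\cdots U_1'\,U_0^{-1}\,U_1\cdots U_m\,U_{m+1}$$
in $\widehat Y$.

\begin{lemma}\label{lem:gen}
	The group $\widehat H_0$ is finitely generated.
	The map $\widehat H_0\to H_0$ is onto, and its kernel is normally generated by the loops $\gamma$.
\end{lemma}
\begin{proof}
	The edges labelled $x_2(0)$, together with those labelled $x_1(0)$ in the bottom row, form a spanning tree.
	So each edge of $\widehat Y$ represents an element of $\widehat H_0$.
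	Call an edge {\em known} if this element lies in the subgroup generated by the finitely many loop edges at $(0,0)$, $(1,0)$ and $(2,0)$.
	If an edge occurs once on the boundary of a cell and all the other edges there are known, then it is known.

	Suppose that the $z$- and $v$-loops at $u$ are known, along with one $x_k$-edge leaving $u$.
	Let $o_1,o_2$ and $o_3,o_4$ be the positions of $x_k,y_k^{-1}$ in the two templates of (R1).
	From $x_k(i)$ we obtain $y_k(i+k_{o_2}-k_{o_1})$, and then $x_k(i+k_{o_2}-k_{o_1}+k_{o_3}-k_{o_4})$.
	The last shift is non-zero modulo $p$, so all $x_k$- and $y_k$-edges leaving $u$ are known.
	By (R2), so are the $z$- and $v$-loops at $u+\eps_k$.

	Moving out along the tree, we obtain all $z$- and $v$-loops and all edges parallel to tree edges.
	Then (R3) and (R1) give the remaining $x_1$- and $y_1$-edges, one row at a time, and (R4) gives all the colour loops.
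	For $i\in W$, the point $(i,j)$ is marked when $j$ is large, so (R5) gives all the $h$-loops.
	Thus every edge is known.

	For the second statement, use the cells of each band to eliminate $e_0,\dots,e_m$ in turn.
	Only the last cell of a complete band remains, and its boundary becomes $\gamma$.
\end{proof}

We finish this section with the geometry of $H_0$.
Let $\widetilde\Delta$ be the union of the paths from 1 in the Cayley graph of $G$ whose labels can be read from $(0,0)$ in $\Delta_p$.
Then $\psi$ induces a covering map $\widetilde\Delta\to\Delta_p$ with deck group $H_0$.
By Proposition \ref{prop:G}, a relator loop with $\ell/20$ consecutive edges in $\widetilde\Delta$ is contained in $\widetilde\Delta$.

\begin{proposition}\label{prop:geom}
	\leavevmode
	\begin{enumerate}
		\item Every geodesic between vertices of $\widetilde\Delta$ lies in $\widetilde\Delta$.
		\item If $g\in\ker\psi\smallsetminus H_0$, then the set of vertices of $\widetilde\Delta$ within distance $\rho$ of $g\widetilde\Delta$ has diameter at most $\ell+2\rho$. Hence $H_0$ is malnormal in $\ker\psi$.
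		\item The element $h_i=x_1(0)^i\,h(0)\,x_1(0)^{-i}$ lies in $H_0$ if and only if $i\in W$.
	\end{enumerate}
\end{proposition}
\begin{proof}
	If (1) fails, there is a geodesic $\kappa$ with distinct endpoints in $\widetilde\Delta$ and no edge in $\widetilde\Delta$.
	Close it up with a shortest path $\tau$ in $\widetilde\Delta$.
	The label of $\kappa\tau$ is reduced, so some subpath $s$ of length more than $3\ell/4$ lies on a relator loop.
	At most $\ell/2$ edges of $s$ lie in $\kappa$, so more than $\ell/4$ lie in $\tau$, and the loop is contained in $\widetilde\Delta$.
	Then $s$ is a subpath of $\tau$, and $\tau$ can be shortened, a contradiction.

	For (2), note first that $\widetilde\Delta$ and $g\widetilde\Delta$ are disjoint.
	Indeed, if $u$ and $gu$ are both vertices of $\widetilde\Delta$, then they have the same image under $\psi$, so $g\in H_0$.
	Take two vertices of $\widetilde\Delta$, each joined to $g\widetilde\Delta$ by a geodesic of length at most $\rho$.
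	Pass to subpaths $\kappa_1,\kappa_2$ running from $\widetilde\Delta$ to $g\widetilde\Delta$ with no edge in either.
	Join their initial points by a geodesic $\tau\subset\widetilde\Delta$ and their terminal points by a geodesic $\tau'\subset g\widetilde\Delta$.
	It suffices to show that one of $\tau,\tau'$ has length less than $\ell$.

	Suppose not.
	The label of $\tau\kappa_2\tau'^{-1}\kappa_1^{-1}$ is reduced, so some subpath $s$ of length more than $3\ell/4$ lies on a relator loop.
	Since $s$ is not geodesic and $|s|\leq\ell$, it has an edge in exactly one $\kappa_i$.
	So the loop lies in neither $\widetilde\Delta$ nor $g\widetilde\Delta$, and $s$ has fewer than $\ell/20$ edges in each of $\tau,\tau'$.
	This leaves more than $\ell/2$ edges in the geodesic $\kappa_i$, a contradiction.
	Finally, $H_0\cap gH_0g^{-1}$ lies within distance $|g|$ of $g\widetilde\Delta$, so it is finite and therefore trivial.

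	For (3), if $i\in W$, then $h_i$ labels a loop at $(0,0)$.
	Conversely, if $h_i\in H_0$, then $x_1(0)^i$ and $x_1(0)^ih(0)$ are vertices of $\widetilde\Delta$.
	By (1), the edge between them lies in $\widetilde\Delta$, so there is an $h$-loop at $(i,0)$.
\end{proof}

\section{A second embedding of the subgroup}

We now cut each band along its middle and insert the loop $w_nw_n'^{-1}$ in the cut.

Let $S'$ be obtained from $S$ by replacing each letter $e(i)$ with two letters $c(i)$ and $d(i)$.
Let $D$ be a quotient of $F$.
Define a set of words $R'$ in $F(S')*P(D)$ as follows.
Keep the elements of $R$ that involve no $e(i)$.
Replace each $e(i)U$ coming from a bracket with
$$d(i)^{-1}Uc(i).$$
Replace each $e(i)Ue(j)^{-1}U'$ coming from a pair $(\sigma,\sigma')$ with the two words
$$d(i)^{-1}Ud(j)\,\sigma'^{-1}\qquad\text{and}\qquad c(j)^{-1}U'c(i)\,\sigma,$$
where $\sigma,\sigma'\in\{a^{\pm1},b^{\pm1}\}$ are regarded as non-trivial elements of $P(D)$.
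Put
$$L(D)=\big(F(S')*P(D)\big)\big/\ncl{R'}.$$
The group $L(F)$ is finitely presented, and $L(D)$ is its quotient by the normal closure of $\ker(F\to D)$.

Each cyclic word in $R'$ has length at least $\ell/2$.
At most three of its letters are outside $S^{\pm1}$, and these are consecutive.
So $R'$ is sparse by Proposition \ref{prop:G}.
Applying Lemma \ref{lem:sctame} twice, we see that $D$ is tame in $L(D)$.

The cells of $\widehat Y$ are labelled by elements of $R'$, so reading labels gives a homomorphism $\iota\colon\widehat H_0\to L(F)$.

\begin{proposition}\label{prop:L}
	The kernel of $L(F)\to L(A)$ is the normal closure of $\iota(\ker(\widehat H_0\to H_0))$.

	The induced homomorphism $H_0\to L(A)$ is injective, and its image meets every conjugate of $A$ trivially.
\end{proposition}
\begin{proof}
	Consider a complete band spelling $\omega_n$.
	Write $c_j,d_j$ for the letters that replace the label of $e_j$.
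	In $L(F)$ we have
	$$c_m^{-1}\gamma c_m=(c_m^{-1}U_m'\cdots U_1'c_0)(c_0^{-1}U_0^{-1}d_0)(d_0^{-1}U_1\cdots U_md_m)(d_m^{-1}U_{m+1}c_m)=w_n^{-1}w_n'.$$
	This is conjugate to $r_n^{-1}$ by Proposition \ref{prop:simple}.
	Every $n$ occurs, so the first statement follows from Lemma \ref{lem:gen}.

	The map $L(A)\to L(1)$ kills $A$.
	So for the second statement, it is enough to prove that $H_0\to L(1)$ is injective.
	We build a labelled graph $\Xi$ over $F(S')*Q$, starting from the 1-skeleton of $\widehat Y$.
	For each band, complete or not, add a separate copy of the Cayley graph of $Q$ with respect to $Q\smallsetminus\{1\}$.
	Suppose that the band spells a prefix of $\omega_n$.
	From the vertex carrying $e_j$, add an edge labelled $c_j$ to the element of this copy given by the first $j$ letters of $w_n$.
	Add also an edge labelled $d_j$ to the element given by the first $j$ letters of $w_n'$.
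	Since $w_n$ and $w_n'$ are self-avoiding, $\Xi$ is folded.

	Each cell of $Y$ gives one or two loops in $\Xi$, labelled by the corresponding elements of $R'$.
	For the last cell of a complete band, this uses the fact that $w_n=w_n'$ in $Q$.
	Now take a path in $\Xi$ labelled by more than half of a relator of $L(1)$.
	It has $\ell/20$ consecutive edges in $\widehat Y$.
	By Proposition \ref{prop:G}, they lie on a cell of $Y$ labelled by the corresponding element of $R$, and so the path lies on one of the loops just described.
	Hence $\Xi$ is closed, and these are its only relator loops.

	It follows that $\Xi^+$ is the complex obtained from $Y$ by collapsing one arc in each band, namely the arc that runs across the middle cells through the midpoints of $e_0,\dots,e_m$.
	These arcs are disjoint, so $Y\to\Xi^+$ is a homotopy equivalence.
	By Lemma \ref{lem:closed}, a loop in $\widehat Y$ whose label is trivial in $L(1)$ is null-homotopic in $Y$, as required.
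\end{proof}

\section{Branched covers and a finitely presented kernel}

We know that $H_0$ is malnormal in $\ker\psi$, but we need it to be malnormal in a finitely presented group.
To arrange this, we place a finite cover of our square complex in a hyperplane of a three-dimensional branched cover, of the kind used in \cite{brady}.

\begin{theorem}\label{thm:fibre}
	Let $X$ be a finite connected VH square complex whose vertex links are connected and have girth at least 6.
	Let $\psi\colon\pi_1(X)\to\Z^2$ be a homomorphism.
	Then there are a finite index subgroup $G_1\leq\pi_1(X)$, a torsion-free hyperbolic group $\Gamma$ containing $G_1$ as a malnormal quasiconvex subgroup, and a homomorphism $\Psi\colon\Gamma\to\Z^2$ which agrees with $\psi$ on $G_1$ and has finitely presented kernel.
\end{theorem}

The proof takes up the rest of this section.
We will use Agol's theorem \cite{agol} that a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special.

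The link condition makes $X$ non-positively curved and $\pi_1(X)$ hyperbolic.
So $X$ has a finite special cover $X'$.
In it, hyperplanes are two-sided, and distinct edges leaving a vertex are dual to distinct oriented hyperplanes.

For $k=1,2,3$, let $\Theta_k$ be a graph with two vertices $0,1$ and a finite set $E_k$ of edges from $0$ to $1$, each with a {\em weight} in $\Z^2$.
For each $\mu\in\{\pm\eps_1,\pm\eps_2\}$, there is a set $E_k^\mu$ of two edges of weight $\mu$.
In addition, $E_1$ has an edge of weight 0 for each oriented hyperplane of $X'$ dual to horizontal edges, and $E_2$ has one for each oriented hyperplane dual to vertical edges.

Subdivide each square of $X'$ into four.
Send the first half of each oriented edge to the edge of $\Theta_1$ or $\Theta_2$ named by its oriented hyperplane.
This extends to a cubical map $X'\to\Theta_1\times\Theta_2$, which is injective on links by specialness.
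The original vertices go to $o=(0,0)$.
The new vertices have complete bipartite links.

The complement of $o$ in $\Theta_1\times\Theta_2$ deformation retracts to the graph $\Theta_1\times\{1\}\cup\{1\}\times\Theta_2$.
Likewise, the complement of the original vertices in $X'$ retracts to the union of the hyperplanes, and this union immerses in the first graph.
We complete the immersion to a covering.
Add vertices until the fibre over each of the three vertices is a copy of $\Z/n\Z$, with $n$ odd, and extend the partial bijection over each edge to a bijection.
The edges of non-zero weight are not used by $X'$, so their bijections can be chosen freely.
Over the two edges of each $E_1^\mu$ we use $t\mapsto t$ and $t\mapsto-t$.
Over those of each $E_2^\mu$ we use $t\mapsto t$ and $t\mapsto t+1$.

Let $Z\to\Theta_1\times\Theta_2$ be the resulting cover, branched over $o$.
The link of $o$ is the join $E_1*E_2$, and we write $J$ for its preimage.
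The 4-cycle $E_1^\mu*E_2^\mu$ is homotopic to a commutator, with monodromy $t\mapsto t\pm2$.
So its preimage in $J$ is a single cycle.
In particular $J$ is connected, and $Z$ has one vertex over $o$.

The map from $X'$ lifts to $Z$.
The lift is injective on the new vertices and on their links, so it is injective away from the original vertices.
Hence the links of the original vertices become disjoint subgraphs of $J$.
Let $J_0$ be their union.

Now let $M=Z\times\Theta_3$, and let $B\subset M$ be the preimage of the three disjoint graphs
$$B_1=\Theta_1\times\{1\}\times\{0\},\qquad B_2=\{1\}\times\Theta_2\times\{1\},\qquad B_3=\{0\}\times\{0\}\times\Theta_3.$$
A component of $B$ over $B_k$ has a neighbourhood which is its product with the cone on a graph $J_k$, where $J_1=E_2*E_3$, $J_2=E_1*E_3$ and $J_3=J$.
Orient the edges of each $J_k$.
Assign 0 to the edges of $J_0\subset J_3$ and distinct powers of 2 to all the other edges.
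Let $q$ be a prime larger than the sum of these numbers, and let $\widetilde J_k\to J_k$ be the $\Z/q\Z$-cover that they define.
Every embedded cycle of $J_k$ not contained in $J_0$ has non-zero total, and so has connected preimage.
Since $J_k$ is a simple bipartite graph and $J_0$ has no 4-cycles, $\widetilde J_k$ has girth at least 6.

The cones on the covers $\widetilde J_k$ make $M$ into a complex of groups, with local group $\Z/q\Z$ along $B$ and trivial local groups elsewhere.
Let $\Gamma_0$ be its fundamental group.
In the local developments, the link of a vertex over $B_k$ is $E_k*\widetilde J_k$, and the link of any other vertex is $E_1*E_2*E_3$.
These are flag complexes.
A non-positively curved complex of groups is developable \cite[Theorem III.$\mathcal C$.4.17]{bh}.
So $\Gamma_0$ acts properly and cocompactly on a CAT(0) cube complex $\widetilde M$ with these links and with quotient $M$.

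\begin{lemma}\label{lem:hyp}
	The group $\Gamma_0$ is hyperbolic and contains $\pi_1(X')$ as a quasiconvex subgroup.
\end{lemma}
\begin{proof}
	Each cube of $\widetilde M$ is identified with $[0,1]^3$ through the graphs $\Theta_k$, and has three pairwise skew edges lying over $B$.
	By Andreev's theorem \cite{andreev}, there is a compact cube in $\mathbb H^3$ with dihedral angle $\pi/3$ at these three edges and $\pi/2$ at the others, known as a Lambert cube.
	Give each cube this metric.
	The links become spherical joins of discrete sets and of graphs $\widetilde J_k$ with edges of length $\pi/3$.
	These are CAT(1), so the new metric is CAT($-1$) and $\Gamma_0$ is hyperbolic.

	Return to the cubical metric.
	Let $t$ be the midpoint of an edge of $\Theta_3$, and map $X'$ to $Z\times\{t\}$.
	Only the original vertices are sent into $B$.
	Their links are connected and $\widetilde J_3\to J_3$ is trivial over them.
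	So we obtain a homomorphism $\pi_1(X')\to\Gamma_0$, and an equivariant map from the universal cover of $X'$ to a hyperplane of $\widetilde M$.

	This map embeds each link as a full subgraph.
	At a new vertex, this is because the link is complete bipartite.
	At an original vertex, it is because any other edge of $J$ joining two vertices of the link was assigned a non-zero number.
	So the map is a local isometry to a CAT(0) space, and hence an isometric embedding.
	The lemma follows, as hyperplanes are convex.
\end{proof}

Summing weights along loops gives a homomorphism
$$\Psi_0\colon\Gamma_0\to\pi_1(\Theta_1)\times\pi_1(\Theta_2)\times\pi_1(\Theta_3)\to\Z^2.$$
Its image has rank 2, and it vanishes on $\pi_1(X')$.
We study it using Morse theory \cite{bbmorse, bg}.

\begin{lemma}\label{lem:morse}
	Let $\eta\colon\R^2\to\R$ be a non-zero linear map.
	There is a function $f\colon\widetilde M\to\R$ with $f(gu)=f(u)+\eta\Psi_0(g)$, such that for every $r$, the union $\widetilde M_r$ of the cubes on which $f\leq r$ is connected and simply connected.
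\end{lemma}
\begin{proof}
	Choose $\mu\in\{\pm\eps_1,\pm\eps_2\}$ with $\eta(\mu)<0$, and $\delta>0$ less than half of each non-zero $|\eta(\eps_k)|$.
	Let $f_k$ be a function on the universal cover of $\Theta_k$ that changes linearly by $\eta(\mu')+\delta$ along each edge of weight $\mu'$.
	Let $f$ be the pullback of $f_1+f_2+f_3$ to $\widetilde M$.
	The terms $\delta$ cancel around loops in $\Theta_k$, so $f$ is equivariant.
	It is affine on cubes and changes by at least $\delta$ along each edge.

	At a vertex, let $I_k\subset E_k$ be the set of descending directions in the $k$-th factor.
	It contains $E_k^{\mu}$ if the $k$-th coordinate is 0, and $E_k^{-\mu}$ if that coordinate is 1.
	Away from $B$, the descending link is $I_1*I_2*I_3$, which is simply connected.
	Over $B_k$, it is the join of $I_k$ with the preimage in $\widetilde J_k$ of $I_i*I_j$, where $\{i,j,k\}=\{1,2,3\}$.
	The connected graph $I_i*I_j$ contains a 4-cycle with connected preimage.
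	Indeed, any 4-cycle will do when $k=1,2$, and $E_1^\mu*E_2^\mu$ will do when $k=3$.
	So the preimage of $I_i*I_j$ is connected, and the descending link is again simply connected.

	Vertices with heights in $(r,r+\delta]$ are pairwise non-adjacent.
	Up to homotopy, $\widetilde M_{r+\delta}$ is obtained from $\widetilde M_r$ by coning off their descending links.
	So the inclusion of $\widetilde M_r$ in the contractible space $\widetilde M$ induces bijections on $\pi_0$ and $\pi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibre}]
	By Agol's theorem, $\Gamma_0$ has a torsion-free special subgroup $\Gamma_1$ of finite index.
	Let $G_1=\Gamma_1\cap\pi_1(X')$.
	Being quasiconvex, $G_1$ is separable in $\Gamma_1$ and is a retract of a finite index subgroup \cite{hw}.
	Also, there are only finitely many double cosets $G_1gG_1$ for which $G_1\cap gG_1g^{-1}$ is infinite \cite{gmrs}.
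	Separating the non-trivial ones from $G_1$, we find a finite index subgroup $\Gamma\leq\Gamma_1$ in which $G_1$ is malnormal and which has a retraction $\theta\colon\Gamma\to G_1$.

	We use two facts about the invariant $\Sigma^2(\Gamma)$, due to Bieri and Renz \cite{br, renz}.
	It is an open subset of the sphere of characters of $\Gamma$.
	Also, the kernel of a map from $\Gamma$ to an abelian group is finitely presented if every non-zero character vanishing on it lies in $\Sigma^2(\Gamma)$.

	Lemma \ref{lem:morse} shows that the circle of characters $\eta\Psi_0$, with $\|\eta\|=1$, lies in $\Sigma^2(\Gamma)$.
	For an integer $m$, put $\Psi=m\Psi_0+\psi\theta$.
	This agrees with $\psi$ on $G_1$, and $\eta\Psi/m$ tends to $\eta\Psi_0$ uniformly in $\eta$ as $m\to\infty$.
	So for large $m$, all the characters $\eta\Psi$ lie in $\Sigma^2(\Gamma)$, and $\ker\Psi$ is finitely presented.
\end{proof}

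\section{Two finitely presented amalgams}

By Proposition \ref{prop:G}, we can apply Theorem \ref{thm:fibre} to the group $G$ and the homomorphism $\psi$ of Section 4.
Let $N=\ker\Psi$ and $H=H_0\cap G_1$.
Then $N$ is finitely presented, and $H$ is a finitely generated subgroup of $N$ with finite index in $H_0$.

The subgroup $H$ is malnormal in $N$.
Indeed, suppose that $g\in N$ and $H\cap gHg^{-1}\neq1$.
Then $g\in G_1$, since $G_1$ is malnormal in $\Gamma$.
So $\psi(g)=0$, and $g\in H_0$ by Proposition \ref{prop:geom}.

\begin{proof}[Proof of Theorem \ref{mainthm}]
	By Lemma \ref{lem:fg}, it is enough to treat the finitely generated group $A$ fixed in Section 3.
	Proposition \ref{prop:L} allows us to form
	$$K=L(A)*_HN,$$
	and $A$ is tame in $K$ by Lemma \ref{lem:amalgam}.

	It remains to find a finite presentation.
	Let $\widehat H$ be the preimage of $H$ in $\widehat H_0$.
	It has finite index, so it is finitely generated.
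	Hence the pushout $K'$ of the maps $\iota\colon\widehat H\to L(F)$ and $\widehat H\to N$ is finitely presented.
	The kernel of the second map is $\ker(\widehat H_0\to H_0)$, so the image of this kernel under $\iota$ is trivial in $K'$.
	By Proposition \ref{prop:L}, we can therefore replace $L(F)$ with $L(A)$ and $\widehat H$ with $H$ without changing the pushout.
	Thus $K'=K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
	An acylindrically hyperbolic group contains a non-abelian free group, has finite centre and is not a Baumslag--Solitar group \cite{osin}.
	Also, a torsion-free virtually cyclic group is cyclic.
	So each of the five properties passes from a tame subgroup to the whole group.

	The finite presentations of hyperbolic groups can be enumerated \cite{papasoglu}, so the free product of all the groups they present is recursively presented.
	Its action on the Bass--Serre tree shows that it has the fifth property.
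	This gives the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wpthm}]
	The double $N*_HN$ is finitely presented.
	Let $m$ be the factorial of $|G:G_1|$.
	The elements $h_i^m$ lie in $N$, and a search finds words for them in the generators of $N$.
	Since $H_0$ is malnormal in the torsion-free group $\ker\psi$, we have $h_i^m\in H$ exactly when $h_i\in H_0$.
	So by Proposition \ref{prop:geom}, the two copies of $h_i^m$ in the double are equal if and only if $i\in W$.
	Hence the word problem is unsolvable.

	To construct the action, choose a $G_1$-equivariant map $\phi\colon G\to G_1$ at bounded distance from the identity.
	We form a tree of graphs over the Bass--Serre tree of $N*_HN$.
	Each vertex graph is a copy of a Cayley graph of $\Gamma$, on which $N$ acts.
	Each edge graph is a copy of $\widetilde\Delta$, on which $H$ acts.
	Join each vertex $u$ of the base edge graph to $\phi(u)$ in both adjacent vertex graphs, and extend equivariantly.
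	The double acts freely on the resulting graph.

	The number of joining edges at a vertex $g\in\Gamma$ is the number of $H$-orbits of vertices $u$ of $\widetilde\Delta$ with $\Psi\phi(u)=\Psi(g)$.
	For such $u$, the point $\psi(u)$ is within a bounded distance of $\Psi(g)$.
	There are only $|H_0:H|$ orbits over each point of $\N^2$, so the graph has bounded valence.

	Finally, we apply the combination theorem of Bestvina and Feighn \cite{bf}, see \cite{ks} for trees of spaces with no cocompactness assumption.
	It states that a tree of uniformly hyperbolic graphs is hyperbolic if the edge graphs are uniformly quasi-isometrically embedded in the vertex graphs and hallways flare.
	The first condition holds because $\widetilde\Delta$ is convex in the Cayley graph of $G$ and $G_1$ is quasiconvex in $\Gamma$.

	For the second, fix $\rho$ and let $g\in N\smallsetminus H$.
	The intersection of the $\rho$-neighbourhoods of $\phi(\widetilde\Delta)$ and $g\phi(\widetilde\Delta)$ has diameter bounded independently of $g$.
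	When $g\in G_1$, this follows from Proposition \ref{prop:geom}.
	When $g\notin G_1$, it holds because $G_1$ is malnormal and quasiconvex.
	So hallways of a given thinness that cross a vertex graph have bounded girth, and the flaring condition is vacuous.
	Thus the graph is hyperbolic, and Theorem \ref{wpthm} is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agol} I.~Agol, The virtual Haken conjecture, with an appendix by I.~Agol, D.~Groves and J.~Manning, {\em Doc. Math.} 18 (2013), 1045--1087.

\bibitem{andreev} E.~M.~Andreev, On convex polyhedra in Loba\v{c}evski\u{\i} spaces, {\em Mat. Sb.} 81 (1970), 445--478.

\bibitem{bbmorse} M.~Bestvina and N.~Brady, Morse theory and finiteness properties of groups, {\em Invent. Math.} 129 (1997), 445--470.

\bibitem{bf} M.~Bestvina and M.~Feighn, A combination theorem for negatively curved groups, {\em J. Differential Geom.} 35 (1992), 85--101.

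\bibitem{br} R.~Bieri and B.~Renz, Valuations on free resolutions and higher geometric invariants of groups, {\em Comment. Math. Helv.} 63 (1988), 464--497.

\bibitem{bors} J.-C.~Birget, A.~Yu.~Olshanskii, E.~Rips and M.~V.~Sapir, Isoperimetric functions of groups and computational complexity of the word problem, {\em Ann. of Math.} 156 (2002), 467--518.

\bibitem{brady} N.~Brady, Branched coverings of cubical complexes and subgroups of hyperbolic groups, {\em J. London Math. Soc.} 60 (1999), 461--480.

\bibitem{bh} M.~R.~Bridson and A.~Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{bg} K.-U.~Bux and C.~Gonzalez, The Bestvina--Brady construction revisited: geometric computation of $\Sigma$-invariants for right-angled Artin groups, {\em J. London Math. Soc.} 60 (1999), 793--801.

\bibitem{clapham} C.~R.~J.~Clapham, An embedding theorem for finitely generated groups, {\em Proc. London Math. Soc.} 17 (1967), 419--430.

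\bibitem{coulonosin} R.~Coulon and D.~Osin, A non-residually finite group acting uniformly properly on a hyperbolic space, arXiv:1804.09432.

\bibitem{daniriley} P.~Dani and T.~Riley, Fractional distortion in hyperbolic groups, arXiv:2403.08645.

\bibitem{ffz} F.~Fournier-Facio and M.~C.~B.~Zaremsky, Finiteness properties and Higman's rope trick, arXiv:2607.21727.

\bibitem{gmrs} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, Widths of subgroups, {\em Trans. Amer. Math. Soc.} 350 (1998), 321--329.

\bibitem{hw} F.~Haglund and D.~T.~Wise, Special cube complexes, {\em Geom. Funct. Anal.} 17 (2008), 1551--1620.

\bibitem{higman} G.~Higman, Subgroups of finitely presented groups, {\em Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem{imm} G.~Italiano, B.~Martelli and M.~Migliorini, Hyperbolic 5-manifolds that fiber over $S^1$, {\em Invent. Math.} 231 (2023), 1--38.

\bibitem{kw} I.~Kapovich and D.~T.~Wise, The equivalence of some residual properties of word-hyperbolic groups, {\em J. Algebra} 223 (2000), 562--583.

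\bibitem{ks} M.~Kapovich and P.~Sardar, {\em Trees of hyperbolic spaces}, Mathematical Surveys and Monographs, Amer. Math. Soc., 2024.

\bibitem{kazachkov} I.~Kazachkov, The membership problem for right-angled Artin groups and mapping class groups, arXiv:2611.37215.

\bibitem{kropholler} R.~Kropholler, Hyperbolic groups with almost finitely presented subgroups, {\em Groups Geom. Dyn.} 16 (2022).

\bibitem{kli} R.~Kropholler and C.~Llosa Isenrich, Finitely presented kernels of homomorphisms from hyperbolic groups onto free abelian groups of arbitrary rank, preprint, 2023.

\bibitem{kv} R.~Kropholler and V.~Vankov, Finitely generated groups acting uniformly properly on hyperbolic space, arXiv:2007.13880.

\bibitem{limp} C.~Llosa Isenrich, B.~Martelli and P.~Py, Hyperbolic groups containing subgroups of type $F_3$ not $F_4$, {\em J. Differential Geom.} 127 (2024).

\bibitem{ls} R.~C.~Lyndon and P.~E.~Schupp, {\em Combinatorial group theory}, Springer, 1977.

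\bibitem{mw} J.~P.~McCammond and D.~T.~Wise, Coherence, local quasiconvexity, and the perimeter of 2-complexes, {\em Geom. Funct. Anal.} 15 (2005), 859--927.

\bibitem{openairf} OpenAI, A torsion-free hyperbolic group that is not residually finite, preprint, github.com/openai/math, 2026.

\bibitem{openaif} OpenAI, A universal group of type $F_\infty$, preprint, github.com/openai/math, 2026.

\bibitem{osinrel} D.~Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, {\em Mem. Amer. Math. Soc.} 179 (2006), no.~843.

\bibitem{osin} D.~Osin, Acylindrically hyperbolic groups, {\em Trans. Amer. Math. Soc.} 368 (2016), 851--888.

\bibitem{papasoglu} P.~Papasoglu, An algorithm detecting hyperbolicity, in {\em Geometric and computational perspectives on infinite groups}, Amer. Math. Soc., 1996, 193--200.

\bibitem{renz} B.~Renz, Geometric invariants and HNN-extensions, in {\em Group theory (Singapore, 1987)}, de Gruyter, 1989, 465--484.

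\bibitem{rips} E.~Rips, Subgroups of small cancellation groups, {\em Bull. London Math. Soc.} 14 (1982), 45--47.

\bibitem{sapir} M.~Sapir, A Higman embedding preserving asphericity, {\em J. Amer. Math. Soc.} 27 (2014), 1--42.

\bibitem{wagner} F.~Wagner, Malnormal subgroups of finitely presented groups, preprint, 2024.

\bibitem{wise} D.~T.~Wise, Incoherent negatively curved groups, {\em Proc. Amer. Math. Soc.} 126 (1998), 957--964.

\end{thebibliography}

\end{document}
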